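\documentclass[10pt]{amsart}
\usepackage[left=2.8cm, right=2.8cm, top=2.2cm, bottom=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{para}[thm]{}
\numberwithin{equation}{thm}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Spa}{\operatorname{Spa}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\fal}{\mathbf{E}}
\newcommand{\falb}{\overline{\mathscr{B}}}

\title{Almost Local Uniformization and Faltings' $p$-adic Hodge Theory}
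\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Faltings' computation of Galois cohomology requires integral models that are \'etale over toric ones. Whether every smooth rigid space is covered by open subsets with such models is the local uniformization problem. It is open in positive residue characteristic, where the known substitutes use alterations instead of open coverings. We solve it up to an arbitrarily small error, in every dimension and without alterations. Let $C$ be a complete algebraically closed field of residue characteristic $p>0$, and let $\pi\in C$ with $0<|\pi|<1$. Then every smooth rigid space over $C$ has a basis of affinoids which are finite \'etale covers of the unit polydisc, and whose rings of power-bounded elements are \'etale over $\cO_C\langle T_1,\dots,T_d\rangle$ up to $\pi$. A key step is a quantitative purity theorem for covers of the polydisc.

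We deduce an approximate desingularization of all complete valuation rings over $\cO_C$. We also show that Faltings' computation holds on a basis of any smooth rigid space, with constants arbitrarily close to those of the good reduction case.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\begin{para}
Faltings \cite{Fal88,Fal02} relates $p$-adic \'etale cohomology to differential forms in two stages. The first expresses \'etale cohomology through the structural sheaf of the Faltings topos of an integral model. He \cite{He21} proved, by descent along alterations, that this stage needs no hypothesis on the singularities of the model. The second stage computes the cohomology of that sheaf locally. It takes place on affine schemes \'etale over a torus or a toric scheme, where adjoining $p$-power roots of the coordinates preserves normality. For an arbitrary model normality is lost, and the resulting error depends on the model.

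One would like to remove this error by passing to an open covering of the rigid generic fibre. This is what the polystable reduction conjecture of \cite{ALPT19} would allow. Its local form is the analytic version of Zariski's local uniformization problem (cf.~\cite{Zar40,Tem23}). In positive residue characteristic, local uniformization is known in small dimension \cite{CP19} and for special classes of valuations \cite{KK05}, but not in general. The results valid in all dimensions, due to de Jong \cite{dJ96}, Hartl \cite{Har03}, Temkin \cite{Tem13,Tem17} and Zavyalov \cite{Zav21} among others, extend the function field or the valued residue fields, possibly with wild ramification.

Faltings' theory tolerates arbitrarily small powers of $p$. In this article we prove local uniformization with that precision and with no extension of fields.
\end{para}

\begin{para}
Let $C$ be a complete algebraically closed valuation field of height $1$ and of residue characteristic $p>0$. It may have characteristic $0$ or $p$. We write $\fm$ for the maximal ideal of $\cO_C$, and $A^\circ$ for the ring of power-bounded elements of an affinoid $C$-algebra $A$. Let $\BB^d$ be the closed unit polydisc and $\TT^d\subseteq\BB^d$ the torus $\{|T_1|=\dots=|T_d|=1\}$. The following is Faltings' definition of an almost \'etale covering, imposed for a single element $\pi$.
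\end{para}

\begin{defn}\label{defn:pi-etale}
Let $\pi\in\cO_C$ be nonzero. A morphism $\Spa(B)\to\Spa(A)$ of reduced affinoids over $C$ is \emph{$\pi$-\'etale} if it is finite \'etale and if its diagonal idempotent $e\in B\otimes_AB$ satisfies
\begin{align}\label{eq:pi-etale}
\pi e=\sum_{i=1}^m x_i\otimes y_i\qquad\text{with } x_i,y_i\in B^\circ .
\end{align}
\end{defn}

In this case $B^\circ$ is projective over $A^\circ$ up to $\pi$, and the two lowest homology groups of the cotangent complex of $A^\circ\to B^\circ$ are killed by $\pi^3$ (cf.~\ref{prop:basic}).

\begin{thm}[Almost local uniformization, cf.~\ref{thm:main}]\label{thm:intro-main}
Let $X$ be a smooth rigid space of pure dimension $d$ over $C$, viewed as an adic space, and let $\pi\in\fm$ be nonzero. Then the affinoid open subsets of $X$ admitting a $\pi$-\'etale morphism to $\BB^d$ form a basis of the topology of $X$. The same holds with $\TT^d$ in place of $\BB^d$.
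\end{thm}

Thus, for every rational $\epsilon>0$, a smooth proper variety over $\mathbb{C}_p$ is covered by finitely many affinoids whose canonical integral models are smooth up to $p^\epsilon$. There is no condition on $p$, on $d$, or on the rank and the defect of the valuations involved.

\begin{rem}
The statement is false for $\pi=1$, already for curves. Indeed, a connected $1$-\'etale cover of $\BB^d$ has smooth reduction, so an invertible function on it has constant absolute value in $|C^\times|$. Hence no such open subset of $\mathbb{G}_m$ contains a point $x$ with $|T(x)|\notin|C^\times|$.

The exact statement that one expects involves logarithmic structures, and we do not prove it. Nor do we prove that the integral models in \ref{thm:intro-main} can be glued into a single formal model of $X$.
\end{rem}

In terms of valuation rings, we obtain the following approximate desingularization.

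\begin{cor}[cf.~\ref{cor:valuation}]
Let $V$ be a $\pi$-adically complete valuation ring extension of $\cO_C$, where $\pi\in\fm$ is nonzero. Then any homomorphism from a topologically finitely generated $\cO_C$-algebra to $V$ factors through $B^\circ$ for some $\pi$-\'etale cover $\Spa(B)$ of a polydisc.
\end{cor}

\begin{para}
The proof also gives a quantitative form of Zariski--Nagata purity. Let $F$ be the completed residue field of $\BB^d$ at the Gauss point. Ramification over this one point controls the whole integral model, independently of the degree of the cover.
\end{para}

\begin{thm}[Quantitative purity, cf.~\ref{thm:purity}]
Let $f:\Spa(B)\to\BB^d$ be finite \'etale and let $E=B\otimes_{C\langle T\rangle}F$. Assume that $\Omega^1_{\cO_E/\cO_F}$ is killed by some $\lambda\in\cO_C$ with $|\lambda|^2>|p|$. Then $f$ is $\pi$-\'etale whenever $0<|\pi|<|\lambda|^{4d}$.
\end{thm}

\begin{para}
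We return to the second stage of Faltings' method. At a single valuation, the Galois cohomology has been computed by He \cite{He25}; see also Bouis \cite{Bou23}. Theorem \ref{thm:intro-main} gives the computation on open neighbourhoods, in terms of free modules over rings of topologically finite type.
\end{para}

\begin{thm}[cf.~\ref{thm:galois}]\label{thm:intro-galois}
Assume that $C$ has characteristic $0$. With $X$ and $\pi$ as in {\rm\ref{thm:intro-main}}, there is a basis of $X$ formed by affinoids $\Spa(B)$ with the following property. Let $R=B^\circ$ and let $(\fal,\falb)$ be the Faltings ringed site of $\Spec(B)\to\Spec(R)$. Then, for all $n\geq1$ and $q\geq 0$, the Kummer classes of suitable units $T_1,\dots,T_d\in R^\times$ define a homomorphism
\begin{align}
\textstyle\bigwedge^q(R/p^nR)^d(-q)\longrightarrow H^q(\fal,\falb/p^n\falb)
\end{align}
whose kernel is killed by $\pi\fm$ and whose cokernel is killed by $(\zeta_p-1)\pi\fm$.
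\end{thm}

Apart from the factor $\pi$, these are the constants for a smooth model. In the same way, Bartenwerfer \cite{Bar79} showed that the higher analytic cohomology of $\cO^+$ on a smooth affinoid is killed by some constant. We show that on a basis this constant can be taken arbitrarily close to a unit (cf.~\ref{prop:acyclic}).

\begin{para}
The proof of \ref{thm:intro-main} uses no blow-up and no induction on the dimension. We measure the quality of \'etale coordinates $t_1,\dots,t_d$, bounded by $1$, by the radius on which the Taylor expansions of all functions converge. For a smooth model this radius can be taken arbitrarily close to $1$. There are four steps.
\begin{enumerate}
\item At a point where the partial derivatives are bounded operators, we choose coordinates whose Jacobian is nearly maximal. A theorem of Gabber--Ramero then forces the Taylor radius at that point to be close to $1$ (\ref{prop:thick}).
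\item We construct a neighbourhood which is stable under translation by a polydisc of nearly that radius. This is an infinite list of inequalities, but for a suitable choice of bounds finitely many of them imply the rest (\ref{prop:stable}).
\item A small translation moves an arbitrary point into such a neighbourhood (\ref{prop:radius}). So the remaining points need no separate analysis.
\item We make the coordinate map finite (\ref{prop:finite}). Translations then bound Tate's normalized traces on the Kummer tower, and almost purity descends from the top of the tower with a small loss (\ref{thm:descent}).
\end{enumerate}
Several ingredients come from earlier work. Nearly orthonormal differentials on a valuation ring appear in Temkin's theory of K\"ahler seminorms \cite{Tem16}, and they are the $\pi$-bases of \cite{He25}. Step (2) is in the tradition of Dwork's generic discs and of the continuity of radii of convergence (cf.~\cite{BDV07}). The thickening of a point used in step (3) is due to Berkovich \cite[\S6.1]{Ber90}. Making an \'etale map finite by adding $p$-th powers is an argument of Kedlaya \cite{Ked05} and Achinger \cite[6.6.1]{Ach17}, extended to algebraically closed fields in \cite{Wan25}. Those results give no bound on the ramification of the cover. Normalized traces go back to Tate \cite{Tat67}.
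\end{para}

\begin{para}
Section \ref{sec:taylor} contains the formal properties of Taylor expansions and step (2). Steps (1) and (3) occupy section \ref{sec:point}. We prove the purity theorems in section \ref{sec:purity} and the main theorem in section \ref{sec:main}. The cohomological applications are in section \ref{sec:coh}.
\end{para}

\section{Notation and Conventions}

\begin{para}
We keep the field $C$ of the introduction. Its residue field $k$ is infinite and $|C^\times|$ is dense in $\mathbb{R}_{>0}$. A \emph{radius} is an element $r\leq1$ of $|C^\times|$. If $E$ is a finite product of valued fields, $\cO_E$ denotes the product of their valuation rings.

A Banach $C$-algebra is \emph{uniform} if its norm is power-multiplicative. Examples are complete valued fields and reduced affinoid algebras with the supremum norm. A bounded homomorphism to a uniform algebra is contractive. If $B$ is uniform and $r$ is a radius, we write $B\langle h/r\rangle$ for the algebra of series in $h=(h_1,\dots,h_d)$ converging on the closed polydisc of radius $r$. It is uniform for the norm $\|\sum b_nh^n\|_r=\max\|b_n\|r^{|n|}$.
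\end{para}

\begin{para}\label{para:wide}
For an affinoid algebra $A$, we write $\Spa(A)=\Spa(A,A^\circ)$. We denote by $\cM(A)$ the Berkovich spectrum, and by $\cH(x)$ the completed residue field at $x\in\cM(A)$. A rational subdomain $U\subseteq\Spa(A)$ is a \emph{wide neighbourhood} of $x\in\cM(A)$ if $\cM(\cO(U))$ is a neighbourhood of $x$ in $\cM(A)$. Such a $U$ contains a Laurent domain whose defining inequalities are strict at $x$. It therefore contains every specialization of $x$ in $\Spa(A)$. A wide neighbourhood of $x$ in $U$ is again one in $\Spa(A)$.
\end{para}

\begin{para}\label{para:finite}
A homomorphism $A\to B$ of affinoid algebras is finite if and only if $A^\circ\to B^\circ$ is integral, if and only if the homomorphism of reductions $\widetilde A\to\widetilde B$ is integral (\cite[6.3.5/1]{BGR84}).

We set $P=\cO_C\langle T_1,\dots,T_d\rangle$, and let $F$ be the completion of its fraction field for the Gauss norm. Let $B$ be finite \'etale over $C\langle T\rangle$ and let $E=B\otimes_{C\langle T\rangle}F$. An element of $B$ lies in $B^\circ$ if and only if its characteristic polynomial has coefficients in $P$. Since $P=C\langle T\rangle\cap\cO_F$, we get
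\begin{align}\label{eq:gauss}
B^\circ=B\cap\cO_E .
\end{align}
In particular, if $b\in B$ and $T_ib\in B^\circ$, then $b\in B^\circ$.
\end{para}

We use two deep results.

\begin{thm}[{Gabber--Ramero, \cite[6.5.20]{GR03}}]\label{thm:GR}
For any valued field extension $L$ of the algebraically closed field $C$, the $\cO_L$-module $\Omega^1_{\cO_L/\cO_C}$ is torsion-free.
\end{thm}

\begin{thm}[{Almost purity, \cite[7.9]{Sch12}, in the form \cite[5.41]{He21}}]\label{thm:AP}
Let $\varpi\in\fm$ be nonzero. Let $Q$ be a flat $\cO_C$-algebra, henselian along $\varpi$, whose $\varpi$-adic completion is perfectoid. Let $Q'$ be the integral closure of $Q$ in a finite \'etale $Q[1/\varpi]$-algebra. Then $Q'$ is almost finite \'etale over $Q$, and it is almost pre-perfectoid in the sense of \cite[5.19]{He21}.
\end{thm}

In particular, for any $\eta\in\fm$, the product of $\eta$ with the diagonal idempotent comes from $Q'\otimes_QQ'$ (\cite[3.1.4]{GR03}).

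\section{Taylor Maps}\label{sec:taylor}

\begin{para}\label{para:chart}
Let $A$ be a smooth affinoid algebra of pure dimension $d$, and $\Omega^1_A$ its module of continuous differentials. A \emph{chart} of $A$ is a tuple $t\in(A^\circ)^d$ such that $dt_1,\dots,dt_d$ is a basis of $\Omega^1_A$. Equivalently, it is an \'etale morphism $\Spa(A)\to\BB^d$. Charts exist locally.

Let $t$ be a chart and $\phi:A\to B$ a bounded homomorphism of Banach algebras. By \'etaleness, $\phi$ lifts uniquely to a $C$-algebra homomorphism $A\to B[[h]]$ which has bounded coefficient maps and sends $t_i$ to $\phi(t_i)+h_i$. For $\phi=\mathrm{id}$ we write this lift as
\begin{align}
\tau_t(a)=\sum_{n\in\mathbb{N}^d}D^{(n)}(a)\,h^n .
\end{align}
By uniqueness, the operators $D^{(n)}$ commute with restriction to rational subdomains, and
\begin{align}\label{eq:iterative}
D^{(m)}D^{(n)}=\tbinom{m+n}{n}D^{(m+n)} .
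\end{align}
\end{para}

\begin{defn}
Let $B$ be a uniform Banach $C$-algebra, $t\in B^d$, and $r$ a radius. A \emph{Taylor map of radius $r$} for $(B,t)$ is a bounded $C$-algebra homomorphism $\tau:B\to B\langle h/r\rangle$ such that $\tau(b)$ has constant term $b$ for all $b$, and $\tau(t_i)=t_i+h_i$ for all $i$.
\end{defn}

A Taylor map is contractive, and it induces Taylor maps of all smaller radii.

\begin{lem}\label{lem:basic}
Let $A$ be as in {\rm\ref{para:chart}} and let $t\in(A^\circ)^d$.
\begin{enumerate}
\item Let $A\to B$ be a bounded homomorphism to a uniform algebra such that $(B,t)$ has a Taylor map. Then $dt_1,\dots,dt_d$ is a basis of $\Omega^1_A\otimes_AB$.
\item Assume that $t$ is a chart, and let $C\langle T,Z\rangle\to A$ be a surjection with $T_i\mapsto t_i$ and $Z_j\mapsto z_j$. Let $r$ be a radius such that $\|D^{(n)}z_j\|\leq r^{-|n|}$ for all $j$ and $n$. Then $\tau_t$ is a Taylor map of radius $\rho$ for any $\rho<r$.
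\end{enumerate}
\end{lem}
\begin{proof}
(1) The coefficients of $h_1,\dots,h_d$ give bounded derivations $A\to B$ dual to the $t_i$. They define a surjection $\Omega^1_A\otimes_AB\to B^d$ between projective modules of rank $d$, which is an isomorphism.

(2) The series $t_i+h_i$ and $\tau_t(z_j)$ lie in the unit ball of $A\langle h/\rho\rangle$. They define a bounded homomorphism $C\langle T,Z\rangle\to A\langle h/\rho\rangle$. By continuity of the coefficient maps, it factors through $A$ and induces $\tau_t$.
\end{proof}

\begin{lem}\label{lem:perturb}
Let $\tau$ be a Taylor map of radius $r$ for $(B,t)$. Let $g\in B^d$ satisfy $\|\tau(g_i)-g_i\|_r<r$ for all $i$. Then $(B,t+g)$ has a Taylor map of radius $r$.
\end{lem}
\begin{proof}
Let $\theta$ be the $B$-algebra endomorphism of $B\langle h/r\rangle$ with $\theta(h_i)=h_i+\tau(g_i)-g_i$. The operator norm of $\theta-\mathrm{id}$ is less than $1$, so $\theta$ is an automorphism. It preserves constant terms. Since $\tau(t_i+g_i)=t_i+g_i+\theta(h_i)$, the map $\theta^{-1}\circ\tau$ is as required.
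\end{proof}

The next lemma shows that finitely many Taylor coefficients control all the others, uniformly in the point.

\begin{lem}\label{lem:newton}
Let $t$ be a chart of $A$, and let $C\langle T,Z_1,\dots,Z_m\rangle\to A$ be a surjection with $T_i\mapsto t_i$ and $Z_j\mapsto z_j$. There is a constant $\Lambda\geq1$ with the following property. Let $r_2<r_1$ be radii and $M\geq1$ an integer such that $\Lambda^2(r_2/r_1)^M<1$. If a point $x\in\cM(A)$ satisfies
\begin{align}
|D^{(n)}z_j|_x\leq r_1^{-|n|}\quad\text{for all $j$ and all $|n|<M$,}
\end{align}
then $|D^{(n)}z_j|_x\leq r_2^{-|n|}$ for all $j$ and all $n$.
\end{lem}
\begin{proof}
Let $I$ be the kernel of the surjection. As $t$ is a chart, there is $G=(G_1,\dots,G_m)\in I^m$ such that the matrix $\partial G/\partial Z-1$ has entries in $I$. Let $\Lambda\geq 1$ bound the Gauss norms of the $G_i$. We set $\delta=\Lambda(r_2/r_1)^M$, so that $\Lambda\delta<1$.

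Let $\zeta\in\cH(x)[[h]]^m$ be the image of $\tau_t(z)$, and $\zeta'$ its truncation in degrees $<M$. By assumption $\|\zeta'\|_{r_1}\leq1$. If $H\in I$ has norm at most $\Lambda$, then $H(t+h,\zeta')$ has $r_1$-norm at most $\Lambda$ and vanishes to order $M$ at $h=0$. Its $r_2$-norm is therefore at most $\delta$. In particular,
\begin{align}
\|G(t+h,\zeta')\|_{r_2}\leq\delta,\qquad \Big\|\frac{\partial G}{\partial Z}(t+h,\zeta')-1\Big\|_{r_2}\leq\delta .
\end{align}
Consider the complete set of all $u\in\cH(x)\langle h/r_2\rangle^m$ with $u(0)=0$ and $\|u\|_{r_2}\leq\delta$. Expanding $G$ in powers of $u$, we see that $u\mapsto u-G(t+h,\zeta'+u)$ preserves this set and is a contraction of ratio at most $\Lambda\delta$. Its fixed point $u$ satisfies $G(t+h,\zeta'+u)=0$.

Since $\partial G/\partial Z$ is the identity at $x$, the equation $G(t+h,\cdot)=0$ has only one formal solution with constant term $z(x)$. Hence $\zeta=\zeta'+u$, and $\|\zeta\|_{r_2}\leq1$.
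\end{proof}

\begin{cor}\label{cor:small}
For any chart $t$ of $A$, the map $\tau_t$ is a Taylor map of some radius.
\end{cor}
\begin{proof}
Apply \ref{lem:newton} at every point with $M=1$, $r_1=1$ and $r_2<\Lambda^{-2}$. Then apply \ref{lem:basic}.(2).
\end{proof}

\begin{prop}\label{prop:stable}
Let $t$ be a chart of $A$ and let $x\in\cM(A)$. Assume that $(\cH(x),t)$ has a Taylor map of radius $r$. Then, for any radius $\rho<r$, there is a wide neighbourhood $U$ of $x$ such that $(\cO(U),t)$ has a Taylor map of radius $\rho$.
\end{prop}
\begin{proof}
We take $z_1,\dots,z_m$ and $\Lambda$ as in \ref{lem:newton}. By the uniqueness in \ref{para:chart}, the Taylor map of $\cH(x)$ is compatible with $\tau_t$. Thus $|D^{(n)}z_j|_x\leq r^{-|n|}$.

Choose radii $\rho<r_3<r_2<r_1<r$ and an integer $M\geq 1$ with $\Lambda^2(r_2/r_1)^M<1$. We set
\begin{align}
c_\nu=r_1^{-\nu}\quad(0\leq\nu\leq M),\qquad c_\nu=r_1^{-M}r_3^{M-\nu}\quad(\nu\geq M).
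\end{align}
These numbers have three properties:
\begin{enumerate}
\item[(i)] $c_\nu>r^{-\nu}$ for $\nu\geq1$;
\item[(ii)] there is an integer $N\geq M$ with $c_\nu\geq r_2^{-\nu}$ for $\nu>N$;
\item[(iii)] $c_{\nu+\mu}\leq c_\nu r_3^{-\mu}$ for all $\nu,\mu\geq0$.
\end{enumerate}
Let $U$ be the Weierstrass domain defined by
\begin{align}\label{eq:U}
|D^{(n)}z_j|\leq c_{|n|}\qquad(1\leq j\leq m,\ 1\leq|n|\leq N).
\end{align}
It is a wide neighbourhood of $x$ by (i). At every point of $\cM(\cO(U))$ we have $|D^{(n)}z_j|\leq r_2^{-|n|}$ for all $n$, by \ref{lem:newton}. So by (ii), the inequalities \eqref{eq:U} hold on $U$ for \emph{all} $n$.

Choose $\gamma_\nu\in C$ with $|\gamma_\nu|=c_\nu$. The $t_i$, together with the elements $u_{j,n}=\gamma_{|n|}^{-1}D^{(n)}z_j$ for $0\leq|n|\leq N$, define a surjection from a Tate algebra onto $\cO(U)$. By \eqref{eq:iterative} and (iii), for all $l\in\mathbb{N}^d$,
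\begin{align}
\|D^{(l)}u_{j,n}\|_U\leq c_{|n|+|l|}/c_{|n|}\leq r_3^{-|l|}.
\end{align}
We conclude by \ref{lem:basic}.(2).
\end{proof}

\section{Charts of Large Taylor Radius}\label{sec:point}

\begin{lem}\label{lem:valuation}
Let $E$ be a finite product of valued field extensions of $C$ of height $1$. Let $\tau:E\to E[[h]]$, $a\mapsto\sum D^{(n)}(a)h^n$, be a $C$-algebra homomorphism with $D^{(0)}=\mathrm{id}$. Let $\Sigma\subseteq\cO_E$ be a subset with $\tau(\Sigma)\subseteq\cO_E[[h]]$. Assume that some nonzero $\lambda\in\cO_C$ satisfies
\begin{align}
\lambda\,\Omega^1_{\cO_E/\cO_C}\subseteq\sum_{s\in\Sigma}\cO_E\,ds .
\end{align}
Then $|D^{(n)}a|\leq|\lambda|^{1-2|n|}$ for all $a\in\cO_E$ and all $n\neq0$.
\end{lem}
\begin{proof}
Let $J$ be the kernel of the multiplication $\cO_E\otimes_{\cO_C}\cO_E\to\cO_E$. As a left $\cO_E$-module it is generated by the elements $\delta a=1\otimes a-a\otimes1$, and $J/J^2=\Omega^1_{\cO_E/\cO_C}$. So for $a\in\cO_E$ there is a relation with finitely many terms,
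\begin{align}
\lambda\,\delta a=\sum_{s\in\Sigma} c_s\,\delta s+\sum_l b_l\,\delta a'_l\,\delta a''_l,\qquad c_s,b_l,a'_l,a''_l\in\cO_E .
\end{align}
We apply the homomorphism $b\otimes a\mapsto b\,\tau(a)$ and take the coefficient of $h^n$:
\begin{align}
\lambda D^{(n)}a=\sum_s c_sD^{(n)}s+\sum_l b_l\sum_{\substack{n'+n''=n\\ n',n''\neq0}}D^{(n')}a'_l\cdot D^{(n'')}a''_l .
\end{align}
We argue by induction on $|n|$, for all $a$ at once. The first sum has norm at most $1$. The second is empty if $|n|=1$, and otherwise has norm at most $|\lambda|^{2-2|n|}$. The estimate follows.
\end{proof}

\begin{para}
Let $A$ be a smooth affinoid algebra with a chart $y=(y_1,\dots,y_d)$, and let $\partial_i=\partial/\partial y_i$. We say that $x\in\cM(A)$ is \emph{thick} if $|\cdot|_x$ is a norm on $C[y]$ and if there is a constant $c$ with $|\partial_ia|_x\leq c|a|_x$ for all $a\in A$ and all $i$.
\end{para}

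\begin{prop}\label{prop:thick}
Let $x\in\cM(A)$ be thick and let $\rho<1$ be a radius. Then $x$ has a wide neighbourhood $U$ with a chart $t$ such that $(\cO(U),t)$ has a Taylor map of radius $\rho$.
\end{prop}
\begin{proof}
The $\partial_i$ preserve the kernel of $|\cdot|_x$, and they extend to bounded derivations of $\cH(x)$. Since $y$ is \'etale, $\cH(x)$ is a finite separable extension of the closure of $C(y)$. By Krasner's lemma, it has a dense subfield $L$ which is finite separable over $C(y)$. The $\partial_i$ preserve $L$, and $dy_1,\dots,dy_d$ is a basis of $\Omega^1_{L/C}$.

For $a\in\cO_L^d$ we set $\mathrm{Jac}(a)=\det(\partial_ja_i)$. The supremum $\Delta$ of $|\mathrm{Jac}(a)|$ over $\cO_L^d$ is positive, and it is finite because $x$ is thick. Choose $\lambda\in\fm$ and a radius $r$ with $\rho<r<|\lambda|^2$. Then choose $s\in\cO_L^d$ with $|\mathrm{Jac}(s)|>|\lambda|\Delta$. After multiplying $s$ by a constant of absolute value slightly less than $1$, we may assume that $|s_i|<1$ for all $i$. By Cramer's rule,
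\begin{align}
\lambda\,da\in\sum_i\cO_L\,ds_i\qquad\text{in }\Omega^1_{L/C},\text{ for all }a\in\cO_L .
\end{align}
By \ref{thm:GR} the same relation holds in $\Omega^1_{\cO_L/\cO_C}$.

As $\mathrm{Jac}(s)\neq0$, the tuple $s$ is a separating transcendence basis of $L$. So there is a homomorphism $\tau:L\to L[[h]]$ lifting the identity, with $\tau(s_i)=s_i+h_i$. By \ref{lem:valuation} with $\Sigma=\{s_1,\dots,s_d\}$, it sends $\cO_L$ into the unit ball of $\cH(x)\langle h/r\rangle$. It therefore extends to a Taylor map of radius $r$ for $(\cH(x),s)$.

Choose $a_1,\dots,a_d,b\in A$ with $b(x)\neq0$ such that $t_i=a_i/b$ satisfies $|t_i-s_i|<r$ in $\cH(x)$. Since $\tau$ is contractive, \ref{lem:perturb} gives a Taylor map of radius $r$ for $(\cH(x),t)$. As $|t_i|_x<1$, the $t_i$ are power-bounded functions on a wide neighbourhood of $x$. Their Jacobian does not vanish at $x$ by \ref{lem:basic}.(1), so they form a chart on a smaller wide neighbourhood. It remains to apply \ref{prop:stable}.
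\end{proof}

\begin{prop}\label{prop:radius}
The conclusion of {\rm\ref{prop:thick}} holds for every point $x\in\cM(A)$.
\end{prop}
\begin{proof}
By \ref{cor:small}, $\tau_y$ is a Taylor map of radius $|\gamma|$ for some nonzero $\gamma\in\cO_C$. Pulling back the Gauss norm of $\cH(x)\langle h/|\gamma|\rangle$, we obtain a point $\widehat x\in\cM(A)$:
\begin{align}
|a|_{\widehat x}=\max_n|D^{(n)}a|_x\,|\gamma|^{|n|} .
\end{align}
This is a norm on $C[y]$. Since $\tau_y(\partial_ia)=\partial\tau_y(a)/\partial h_i$, we have $|\partial_ia|_{\widehat x}\leq|\gamma|^{-1}|a|_{\widehat x}$. Thus $\widehat x$ is thick. Let $U$ be a wide neighbourhood of $\widehat x$ given by \ref{prop:thick}.

For $w\in\cO_C^d$, evaluating $\tau_y$ at $h=\gamma w$ gives an endomorphism $\sigma_w$ of $A$. By \eqref{eq:iterative} it is an automorphism, with inverse $\sigma_{-w}$. Let $x_w$ be the point $a\mapsto|\sigma_w(a)|_x$. We always have $|a|_{x_w}\leq|a|_{\widehat x}$.

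Suppose that $|a|_{\widehat x}\neq0$, and divide the series $\sum_n (D^{(n)}a)(x)\gamma^{|n|}w^n$ by one of its largest coefficients. The result reduces to a nonzero polynomial in $w$ over the residue field of $\cH(x)$. We have $|a|_{x_w}=|a|_{\widehat x}$ as soon as the image of $w$ in $k^d$ is not a zero of this polynomial. As $k$ is infinite, one $w$ achieves this for any finite set of elements $a$. Hence every neighbourhood of $\widehat x$ in $\cM(A)$ contains some $x_w$.

Choose $w$ such that $x_w$ lies in the interior of $\cM(\cO(U))$. The preimage of $U$ under the automorphism $\Spa(\sigma_w)$ is then a wide neighbourhood of $x$. It is isomorphic to $U$, so it has the required chart.
\end{proof}

\section{Quantitative Purity}\label{sec:purity}

We first record in what sense the integral model of a $\pi$-\'etale cover is \'etale.

\begin{prop}\label{prop:basic}
Let $\Spa(B)\to\Spa(A)$ be $\pi$-\'etale, and let $R=B^\circ$.
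\begin{enumerate}
\item Multiplication by $\pi$ on $R$ factors through a finite free $A^\circ$-module.
\item Let $Q$ be an $A^\circ$-algebra which is flat over $\cO_C$ and integrally closed in $Q\otimes_{\cO_C}C$. Let $Q'$ be the integral closure of $Q$ in $B\otimes_{A^\circ}Q$, and $\iota:R\otimes_{A^\circ}Q\to Q'$ the natural map. There is a $Q$-linear map $\iota'$ in the other direction, functorial in $Q$, with $\iota\iota'=\pi$ and $\iota'\iota=\pi$.
\item The module $\Omega^1_{R/A^\circ}$ is killed by $\pi^2$. For any $R$-module $N$, the modules $\operatorname{Ext}^1_R(\mathbb{L}_{R/A^\circ},N)$ and $H_1(\mathbb{L}_{R/A^\circ}\otimes^{\mathrm L}_RN)$ are killed by $\pi^3$.
\end{enumerate}
\end{prop}
\begin{proof}
With the notation of \eqref{eq:pi-etale}, the identity
\begin{align}\label{eq:trace}
\pi b=\sum_i x_i\Tr(y_ib)
\end{align}
holds for $b$ in $B$, or in any base change of $B$. Moreover, the trace of an integral element is integral. Both facts can be checked after splitting the cover. They give (1), and they give (2) with $\iota'(b)=\sum_ix_i\otimes\Tr(y_ib)$.

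(3) By (1), the kernel of $R\otimes_{A^\circ}R\to R\otimes_{A^\circ}B=B\otimes_AB$ is killed by $\pi$. Let $J$ be the diagonal ideal of $R\otimes_{A^\circ}R$, and let $\varepsilon=\pi\sum x_i\otimes y_i\in R\otimes_{A^\circ}R$. Then $J\varepsilon=0$ and $\varepsilon\equiv\pi^2$ modulo $J$. Hence $\pi^2J\subseteq J^2$. Moreover, $\pi^2\mathrm{id}_R$ factors through the bimodule $R\otimes_{A^\circ}R$. So $\pi^2$ kills the Hochschild cohomology of $R$ over $A^\circ$ in positive degrees.

Consider a square-zero extension of the $A^\circ$-algebra $R$ by $N$. By (1), its push-out along $\pi$ splits as an $A^\circ$-module, and is thus given by a Hochschild $2$-cocycle. Its push-out along $\pi^3$ therefore splits as an algebra. This proves the claim for $\operatorname{Ext}^1$. The claim for $H_1$ follows on replacing $N$ by $\operatorname{Hom}(N,\mathbb{Q}/\mathbb{Z})$.
\end{proof}

\begin{para}\label{para:tower}
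Let $f:\Spa(B)\to\BB^d$ be finite \'etale, and let $R=B^\circ$. For a power $q$ of $p$, we set
\begin{align}
P_q=P[S_1,\dots,S_d]/(S_i^q-T_i)=\cO_C\langle S_1,\dots,S_d\rangle,\qquad B_q=B\otimes_PP_q .
\end{align}
The $P$-module $P_q$ is free on the monomials $S^m$ with $m\in\{0,\dots,q-1\}^d$. The algebra $B_q$ is finite \'etale over $C\langle S\rangle$, hence reduced. The ring $R_q=B_q^\circ$ is the integral closure of $P_q$ in $B_q$.
\end{para}

\begin{prop}\label{prop:traces}
Let $\varpi\in\fm$ be a nonzero element dividing $p$. Assume that $(B,T)$ has a Taylor map $\tau$ of radius $|\varpi|$. Then $\varpi^dR_q\subseteq R\otimes_PP_q$ for every $q$.
\end{prop}
\begin{proof}
Choose $\mu\in C$ with $\mu^q=\varpi$. Let $w_1,\dots,w_d$ be variables, and set $g_i=1+\mu w_i$. Since $\varpi$ divides $\binom qj$ for $0<j<q$, we have
\begin{align}
g_i^q-1=\varpi\,W(w_i)
\end{align}
for a monic polynomial $W$ of degree $q$ with coefficients in $\cO_C$. So we may substitute $h_i=T_i(g_i^q-1)$ in $\tau$. This gives a homomorphism $\sigma:B\to B\langle w\rangle$ with $\sigma(T_i)=g_i^qT_i$. We extend it to $\sigma:B_q\to B_q\langle w\rangle$ by $\sigma(S_i)=g_iS_i$. As a homomorphism of affinoid algebras, it sends $R_q$ into $R_q\langle w\rangle$.

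Let $\overline\sigma$ be the composite of $\sigma$ with the projection to
\begin{align}
B_q\langle w\rangle/(W(w_1),\dots,W(w_d))=\bigoplus_mB_q\,w^m=\bigoplus_mB_q\,g^m ,
\end{align}
where $m$ runs through $\{0,\dots,q-1\}^d$. Division by the monic integral polynomial $W$ preserves integrality, so $\overline\sigma(R_q)\subseteq\bigoplus_mR_qw^m$. We have $w^m=\mu^{-|m|}(g-1)^m$ and $|m|<dq$. Therefore
\begin{align}\label{eq:coaction}
\varpi^d\,\overline\sigma(R_q)\subseteq\bigoplus_mR_q\,g^m .
\end{align}
On the other hand $\overline\sigma(b)=b$ for $b\in B$, because the substituted values of the $h_i$ vanish in the quotient.

Now let $b=\sum_mb_mS^m\in R_q$, with $b_m\in B$. Then $\overline\sigma(b)=\sum_mb_mS^mg^m$, and \eqref{eq:coaction} gives $\varpi^db_mS^m\in R_q$. The $q$-th power $(\varpi^db_m)^qT^m$ lies in $B$ and is integral over $P$, so it lies in $R$. By \ref{para:finite} we conclude that $\varpi^db_m\in R$.
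\end{proof}

\begin{thm}\label{thm:descent}
Under the assumptions of {\rm\ref{prop:traces}}, the morphism $f$ is $\eta\varpi^{2d}$-\'etale for every nonzero $\eta\in\fm$.
\end{thm}
\begin{proof}
Let $P_\infty=\varinjlim P_q$ and $R_\infty=\varinjlim R_q$. The ring $P_\infty$ is henselian along $\varpi$, and its completion $\cO_C\langle T^{1/p^\infty}\rangle$ is perfectoid. The ring $R_\infty$ is its integral closure in $B\otimes_PP_\infty$.

Let $e$ be the diagonal idempotent of $f$. By \ref{thm:AP}, the element $\eta e$ of $(B\otimes_{C\langle T\rangle}B)\otimes_PP_\infty$ comes from $R_\infty\otimes_{P_\infty}R_\infty$. By \ref{prop:traces}, the element $\eta\varpi^{2d}e$ comes from $(R\otimes_PR)\otimes_PP_\infty$. The monomial basis of $P_\infty$ gives a $P$-linear retraction $P_\infty\to P$. Applying it, we see that $\eta\varpi^{2d}e$ comes from $R\otimes_PR$.
\end{proof}

\begin{thm}\label{thm:purity}
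Let $f:\Spa(B)\to\BB^d$ be finite \'etale and let $E=B\otimes_{C\langle T\rangle}F$. Assume that $\Omega^1_{\cO_E/\cO_F}$ is killed by some $\lambda\in\cO_C$ with $|\lambda|^2>|p|$. Then $f$ is $\pi$-\'etale whenever $0<|\pi|<|\lambda|^{4d}$.
\end{thm}
\begin{proof}
The Taylor expansion $P\to P[[h]]$ sends the elements of Gauss norm $1$ to units of $\cO_F[[h]]$. By localization and completion, it extends to $\cO_F\to\cO_F[[h]]$. Together with $\tau_T:B\to B[[h]]$, this defines $\tau:E\to E[[h]]$. Lemma \ref{lem:valuation} applies with $\Sigma=\cO_F$. By \eqref{eq:gauss} we get $\|D^{(n)}b\|\leq|\lambda|^{1-2|n|}$ for $b\in B^\circ$ and $n\neq0$. So $(B,T)$ has a Taylor map of any radius less than $|\lambda|^2$.

We can choose $\varpi,\eta\in\fm$ with $|p|<|\varpi|<|\lambda|^2$ and $|\eta\varpi^{2d}|\geq|\pi|$. The conclusion follows from \ref{thm:descent}.
\end{proof}

\section{Almost Local Uniformization}\label{sec:main}

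\begin{prop}\label{prop:finite}
Let $B$ be a nonzero smooth affinoid algebra of pure dimension $d$. Let $t$ be a chart such that $(B,t)$ has a Taylor map $\tau$ of radius $\rho$, and let $\rho'<\rho$ be a radius. Then there is a chart $s$ of $B$ such that $s:\Spa(B)\to\BB^d$ is finite \'etale and $(B,s)$ has a Taylor map of radius $\rho'$.
\end{prop}
\begin{proof}
By Noether normalization, some $u\in(B^\circ)^d$ defines a finite morphism to $\BB^d$. We claim that $s_i=t_i+u_i^q$ works for every large enough power $q$ of $p$.

The series $\tau(u_i)-u_i$ has no constant term and has $\rho$-norm at most $1$. So $\|\tau(u_i)-u_i\|_{\rho'}\leq\rho'/\rho<1$. For elements $a,b$ of norm at most $1$ we have
\begin{align}
\|a^p-b^p\|\leq\|a-b\|\cdot\max(|p|,\|a-b\|).
\end{align}
Hence $\|\tau(u_i^q)-u_i^q\|_{\rho'}$ tends to $0$ as $q$ grows. For $q$ large, $(B,s)$ has a Taylor map of radius $\rho'$ by \ref{lem:perturb}, and $s$ is a chart by \ref{lem:basic}.(1).

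For finiteness we work in the reduction $\widetilde B$, which is integral over $k[\widetilde u]$ (\ref{para:finite}). Choose a monic equation over $k[\widetilde u]$ for each $\widetilde t_i$, and let $N$ bound the degrees of all the coefficients. Suppose that $q>N$. Let $|\cdot|$ be any valuation on $\widetilde B$ which is at most $1$ on $k[\widetilde s]$, and choose $i$ with $|\widetilde u_i|$ maximal. If $|\widetilde u_i|>1$, then $|\widetilde t_i|\leq|\widetilde u_i|^N<|\widetilde u_i|^q$. This gives $|\widetilde s_i|>1$, a contradiction. So $|\widetilde u_j|\leq1$ for all $j$. By the valuative criterion for integrality, the $\widetilde u_j$ are integral over $k[\widetilde s]$, and hence so is $\widetilde B$. Thus $s$ is finite by \ref{para:finite}.
\end{proof}

\begin{thm}\label{thm:main}
Let $X$ be a smooth rigid space of pure dimension $d$ over $C$, and let $\pi\in\fm$ be nonzero. Then every point $\xi$ of the adic space $X$ has a basis of affinoid neighbourhoods admitting a $\pi$-\'etale morphism to $\BB^d$. The same holds with $\TT^d$ in place of $\BB^d$.
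\end{thm}
\begin{proof}
Let $\Spa(A)$ be an affinoid neighbourhood of $\xi$ with a chart; such neighbourhoods form a basis. Let $x\in\cM(A)$ be the generization of height $1$ of $\xi$. Choose nonzero $\varpi,\eta\in\fm$ such that $\varpi$ divides $p$ and $\eta\varpi^{2d}$ divides $\pi$. Choose a radius $\rho$ with $|\varpi|<\rho<1$.

By \ref{prop:radius}, there is a wide neighbourhood $U\subseteq\Spa(A)$ of $x$ with a chart having a Taylor map of radius $\rho$. It contains $\xi$ by \ref{para:wide}. By \ref{prop:finite}, there is a finite \'etale morphism $f:U\to\BB^d$ whose coordinates have a Taylor map of radius $|\varpi|$. By \ref{thm:descent}, $f$ is $\pi$-\'etale.

Finally, $\BB^d$ is covered by the translates of $\TT^d$ by the points of $\{0,1\}^d$. The restriction of $f$ over each translate is still $\pi$-\'etale, and one of them contains $f(\xi)$.
\end{proof}

\begin{cor}\label{cor:valuation}
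Let $\pi\in\fm$ be nonzero, and let $V$ be a $\pi$-adically complete valuation ring extension of $\cO_C$. Let $A_0$ be a topologically finitely generated $\cO_C$-algebra. Then any $\cO_C$-homomorphism $A_0\to V$ factors through $B^\circ$ for some $\pi$-\'etale morphism $\Spa(B)\to\BB^d$.
\end{cor}
\begin{proof}
Let $A$ be the image of $A_0[1/\pi]$ in the field $V[1/\pi]$. It is an affinoid domain. The map $\Spa(V[1/\pi],V)\to\Spa(A)$ sends the closed point to a point $\xi$ with support $(0)$. As $C$ is algebraically closed, $A$ is generically smooth, so $\xi$ lies in the smooth locus. Let $\Spa(B)$ be a neighbourhood of $\xi$ in that locus given by \ref{thm:main}. The map factors through $\Spa(B)$, which gives $A_0\to B^\circ\to V$.
\end{proof}

\section{Faltings' Computation of Galois Cohomology}\label{sec:coh}

\begin{para}\label{para:galois}
In this paragraph and the next theorem, $C$ has characteristic $0$. Let $\Spa(B)\to\TT^d$ be $\pi$-\'etale and let $R=B^\circ$. By \ref{thm:main}, every smooth rigid space has a basis of such affinoids. Let $(\fal,\falb)$ be the Faltings ringed site of $\Spec(B)\to\Spec(R)$ (\cite[7.7]{He21}). We set
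\begin{align}
Q=\cO_C\langle T^{\pm1}\rangle,\qquad Q_\infty=\varinjlim_m\cO_C\langle T^{\pm1/p^m}\rangle,\qquad\Gamma=\mathbb{Z}_p(1)^d .
\end{align}
Let $R_\infty$ be the integral closure of $Q_\infty$ in $B\otimes_QQ_\infty$. Then $\Spec(R_\infty[1/p])$ is a pro-finite \'etale $\Gamma$-torsor over $\Spec(B)$. For $n\geq1$ and $q\geq0$ it defines homomorphisms
\begin{align}\label{eq:kummer}
\textstyle\bigwedge^q(R/p^nR)^d(-q)=H^q(\Gamma,R/p^nR)\longrightarrow H^q(\Gamma,R_\infty/p^nR_\infty)\longrightarrow H^q(\fal,\falb/p^n\falb).
\end{align}
\end{para}

\begin{thm}\label{thm:galois}
We keep the notation of {\rm\ref{para:galois}}.
\begin{enumerate}
\item The composite \eqref{eq:kummer} has kernel killed by $\pi\fm$ and cokernel killed by $(\zeta_p-1)\pi\fm$.
\item The homomorphism $(R/p^nR)^d\to\Omega^1_{R/\cO_C}/p^n$ given by the $d\log T_i$ has kernel killed by $\pi^3$ and cokernel killed by $\pi^2$.
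\end{enumerate}
\end{thm}
\begin{proof}
(1) We may compute in the pro-\'etale Faltings site (\cite[8.2]{He21}). Consider an object of this site lying over an affine scheme, and let $S$ be the ring of sections of $\falb$ on it. By \cite[8.13]{He21}, if $S$ is almost pre-perfectoid, then the cohomology of $\falb/p^n\falb$ on this object is almost isomorphic to $S/p^nS$ placed in degree $0$. The terms of the \v Cech nerve of our torsor have as rings of sections the rings of locally constant functions $\Gamma^j\to R_\infty$. These are almost pre-perfectoid, because $R_\infty$ is so by \ref{thm:AP}. Hence the last arrow of \eqref{eq:kummer} is an almost isomorphism.

By \ref{prop:basic}.(2), the map $R\otimes_QQ_\infty\to R_\infty$ has a $\Gamma$-equivariant inverse up to $\pi$. The same is then true modulo $p^n$ and on cohomology. We have
\begin{align}
(R\otimes_QQ_\infty)/p^n=\bigoplus_{\alpha\in(\mathbb{Z}[1/p]\cap[0,1))^d}(R/p^nR)\,T^\alpha .
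\end{align}
For $\alpha\neq0$, some $\gamma\in\Gamma$ acts on the corresponding summand by $\zeta_p$. Since $\gamma$ acts trivially on the cohomology of $\Gamma$, the cohomology of this summand is killed by $\zeta_p-1$. The summand $\alpha=0$ gives the source of \eqref{eq:kummer}. This proves (1).

(2) The $d\log T_i$ form a basis of $\Omega^1_{Q/\cO_C}/p^n$. By the transitivity triangle for $\cO_C\to Q\to R$, the cokernel is $\Omega^1_{R/Q}/p^n$, and the kernel is a quotient of $H_1(\mathbb{L}_{R/Q}\otimes_R^{\mathrm L}R/p^nR)$. We conclude by \ref{prop:basic}.(3).
\end{proof}

We end with the analytic topology, for $C$ of any characteristic.

\begin{prop}\label{prop:acyclic}
Let $f:U\to\BB^d$ be $\pi$-\'etale. Then $H^i(U,\cO_U^+)$ is killed by $\pi\fm$ for all $i>0$.
\end{prop}
\begin{proof}
Let $\cG=\fm\cO^+$ be the sheaf of topologically nilpotent functions. It suffices to show that $\pi$ kills $H^i(U,\cG)$. By a theorem of Bartenwerfer (\cite{Bar82}, see also \cite{vdP82}), $H^i(\BB^d,\cG)=0$ for $i>0$. By \eqref{eq:trace}, multiplication by $\pi$ on $f_*\cG_U$ factors through a finite sum of copies of $\cG_{\BB^d}$. So it remains to see that $\mathrm{R}^jf_*\cG=0$ for $j>0$.

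The stalk of $\mathrm{R}^jf_*\cG$ at a point $v$ is $H^j(Z,\cG)$, where $Z$ is the preimage of the set of generizations of $v$. The space $Z$ is the disjoint union of the closures $Z_l$ of its finitely many points $x_l$ of height $1$. At every point of $Z_l$, the stalk of $\cO/\cG$ is $\cH(x_l)/\fm\cO_{\cH(x_l)}$. So $\cO/\cG$ is constant on the irreducible space $Z_l$, and has no higher cohomology there. By Tate's acyclicity theorem, $H^j(Z,\cO)=0$ for $j>0$. Finally, $H^0(Z,\cO)$ has dense image in $\prod_l\cH(x_l)$, because this product is the tensor product of $\cO(U)$ with the completed residue field of $v$ over $C\langle T\rangle$. Hence $H^0(Z,\cO)\to H^0(Z,\cO/\cG)$ is surjective. The long exact sequence gives $H^j(Z,\cG)=0$ for $j>0$.
\end{proof}

\end{document}
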